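\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[letterpaper,margin=1.2in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Pf}{\operatorname{Pf}}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem*{THMA}{Theorem A}
\newtheorem*{THMB}{Theorem B}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Bi-Lipschitz homeomorphic hypersurfaces with different multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct germs of normal complex hypersurfaces in $\C^{12}$ that are
bi-Lipschitz homeomorphic for the outer metric and have different
multiplicities. The earlier examples of this phenomenon, due to
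Birbrair--Fernandes--Sampaio--Verbitsky \cite{BFSV} and
Fernandes--Jelonek--Sampaio \cite{FJS}, are not hypersurfaces. Our germs are
cones, so the degree of an affine hypersurface is not a bi-Lipschitz
invariant either.
\end{abstract}

\maketitle

\section{Introduction}

We show that the outer Lipschitz geometry of a complex hypersurface determines
neither its multiplicity nor its degree:

\begin{THMA}
For every $n\geq 12$ there are germs of normal analytic hypersurfaces $X_1$ and
$X_2$ at the origin of $\C^n$ that have different multiplicities and admit a
bi-Lipschitz homeomorphism $(X_1,0)\to (X_2,0)$.
\end{THMA}

\begin{THMB}
There are homogeneous polynomials $f_1,f_2$ on $\C^{12}$, of different and
arbitrarily large degrees, such that the hypersurfaces $X_i=f_i^{-1}(0)$ are
reduced and normal and admit a bi-Lipschitz homeomorphism $X_1\to X_2$ fixing
the origin.
\end{THMB}

\noindent
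Theorem A follows from Theorem B by taking products with $\C^{n-12}$.

Distances in both theorems are those of the surrounding Euclidean space, but the
homeomorphisms are defined only on the hypersurfaces. The distinction matters:
our examples are not ambiently homeomorphic (Remark \ref{REM:AMBIENT}), and we do
not settle the version of the problem in which the homeomorphism is required to
be defined on a neighborhood of the origin in $\C^n$.

Zariski \cite{ZARISKI} asked whether the multiplicity of a hypersurface depends
only on its embedded topological type. Counterexamples were recently announced in
\cite{OA1,OA2}, which gives added interest to the metric forms of his question.
Invariance under ambient bi-Lipschitz homeomorphisms was proved for $n=3$ by
Fernandes--Sampaio \cite{FS} and for $n\le 4$ by Sampaio \cite{SAMPAIO}. For
bi-Lipschitz homeomorphisms between the germs themselves, multiplicity is an
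invariant of curves and of surfaces in any codimension; see Fern\'andez de
Bobadilla--Fernandes--Sampaio \cite{BFS} and the references there.
Birbrair--Fernandes--Sampaio--Verbitsky \cite{BFSV} showed that this fails in
dimension three, using cones over different embeddings of $\PP^1\times\PP^1$ whose
links are all diffeomorphic to $S^2\times S^3$. Cones with isolated singularities
in every dimension at least three were then given in \cite{FJS}. None of these
examples is a hypersurface, and to our knowledge the case of hypersurfaces has
remained open.

As in \cite{BFSV}, we identify the links of two cones by means of the
classification of manifolds. The new difficulty is that the middle Betti number
of a smooth projective hypersurface grows with its degree. We therefore use
projective hypersurfaces that are singular along a surface, and we have to match
their links as stratified spaces. They are obtained by pulling back the
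hypersurface
\[
\Pf(M)+u_1^3+u_2^5+u_3^\gamma=0
\]
under general polynomial maps. The exponents are chosen so that the transversal
singularity has a sphere as its link. This makes the stratified link depend on
just two Euler characteristics. The degrees of the entries of the skew matrix $M$
then provide enough parameters to keep both numbers fixed while the total degree
changes. The idea of producing diffeomorphic varieties by solving Diophantine
equations in their defining degrees goes back to the work of Libgober--Wood
\cite{LW} on complete intersections.

Section \ref{SEC:BACKGROUND} collects background on cones, skew matrices and
highly connected manifolds. The hypersurfaces are constructed in Section
\ref{SEC:PFAFF}, and their links are classified in Section \ref{SEC:LINKS}. In
Section \ref{SEC:PROOFS} we solve the Diophantine equations and deduce the two
theorems.

\vspace{0.1in}
\noindent\textbf{Notational Conventions}:\\
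Homology has integer coefficients, and $h$ is the hyperplane class. A
\emph{framing} of a manifold is a homotopy class of trivializations of its stable
tangent bundle. The \emph{standard} framing of $S^k\times D^k$, or of a boundary
connected sum $\natural^m(S^k\times D^k)$, comes from its usual embedding in
$\R^{2k}$. For a tuple $a=(a_i)$ we write $p_j=\sum_i a_i^j$.

\section{Background}
\label{SEC:BACKGROUND}

\subsection{Cones}

\begin{lemma}\label{LEM:CONE}
Let $\phi:L_1\to L_2$ be a homeomorphism between compact subsets of the unit
sphere of $\C^n$, with $\phi$ and $\phi^{-1}$ locally Lipschitz. Then
$tz\mapsto t\phi(z)$, $t\geq0$, is a bi-Lipschitz homeomorphism between the cones
over $L_1$ and $L_2$.
\end{lemma}

\begin{proof}
By compactness $\phi$ is bi-Lipschitz. Now use the identity
$|tz-t'z'|^2=(t-t')^2+tt'|z-z'|^2$ for unit vectors $z,z'$.
\end{proof}

\subsection{Skew matrices of forms}

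Let $a=(a_1,\dots,a_{2r})$ be a tuple of positive integers with $r\geq2$, and put
$d=p_1$. Let $M$ be a general skew $2r\times 2r$ matrix whose $(i,j)$ entry is a
form of degree $a_i+a_j$. Its Pfaffian has degree $d$. Define $P$ and $P'$ by
\begin{align}
45\,P&=p_1^6-5p_1^3p_3-5p_3^2+9p_1p_5,\label{EQN:P}\\
105\,P'&=p_1^8-7p_1^5p_3+14p_1^3p_5+7p_3p_5-15p_1p_7.\label{EQN:PPRIME}
\end{align}
These are the Schur $P$-functions $P_{(3,2,1)}$ and $P_{(4,3,1)}$. To check this,
use the following formulas from \cite[III.8]{MACDONALD}: $P_{(i,j,k)}=Q_{(i,j,k)}/8$,
\begin{gather*}
Q_{(i,j,k)}=q_iQ_{(j,k)}-q_jQ_{(i,k)}+q_kQ_{(i,j)},\qquad
Q_{(i,j)}=q_iq_j+2\sum_{l=1}^j(-1)^lq_{i+l}q_{j-l},\\
\sum_i q_it^i=\exp\Big(2\sum_{j\text{ odd}}p_jt^j/j\Big).
\end{gather*}
Both functions vanish on tuples with two entries, and $P>0$ on tuples with at
least three positive entries. The next lemma is a special case of formulas of
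Harris--Tu \cite{HT} and Pragacz \cite{PRAGACZ}.

\begin{lemma}\label{LEM:DEGENERACY}
On $\PP^N$ with $8\le N\le14$, the matrix $M$ has corank at most $4$ everywhere.
The locus $Z_0$ where the corank is $4$ is smooth of codimension $6$. If $\cK$ is
the kernel bundle on $Z_0$, then the normal bundle of $Z_0$ is $\Lambda^2\cK^*$
and $c_1(\cK^*)=dh$. The push-forwards to $\PP^N$ of $1$ and $c_2(\cK^*)$ are
$Ph^6$ and $P'h^8$.
\end{lemma}

\begin{proof}
The skew matrices of corank $4$ and $6$ have codimension $6$ and $15$, and the
normal space at a matrix of corank $4$ is the space of skew forms on its kernel.
Bertini's theorem thus gives the statements on smoothness and on the normal
bundle. View $M$ as a skew form on $\mathcal E=\bigoplus\mathcal O(-a_i)$. Since
$\mathcal E/\cK$ is symplectic, $\det\cK=\det \mathcal E=\mathcal O(-d)$.

On the Grassmann bundle of rank $4$ subspaces $\cK\subset \mathcal E$, the variety
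$Z_0$ is the zero locus of a transverse section of
$\Lambda^2\mathcal E^*/\Lambda^2(\mathcal E/\cK)^*$. Hence the Schur class
$s_\sigma(\cK^*)$ pushes forward to $h^{6+|\sigma|}$ times
\[
\sum_{|I|=4}s_\sigma(a_I)\prod_{i<j\in I}(a_i+a_j)
\prod_{i\in I,\,j\notin I}\frac{a_i+a_j}{a_i-a_j},
\]
where the sum is evaluated as a polynomial in $a$. By the bialternant formula for
$s_\sigma$, this is the sum over ordered quadruples $(i_1,\dots,i_4)$ of distinct
indices of
\[
\prod_{t=1}^4\Big(a_{i_t}^{\sigma_t+4-t}
\prod_{j\notin\{i_1,\dots,i_t\}}\frac{a_{i_t}+a_j}{a_{i_t}-a_j}\Big).
\]
Take $\sigma=\emptyset$ or $(1,1)$, so that $\sigma_4=0$. For an odd number of
variables one has $\sum_i\prod_{j\ne i}(a_i+a_j)/(a_i-a_j)=1$, as the residues of
$z^{-1}\prod_j(z+a_j)/(z-a_j)$ show. Summing over $i_4$ therefore removes the
factor with $t=4$. What remains is the defining formula for
$P_{\sigma+(3,2,1)}$; see \cite[III.2]{MACDONALD}.
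\end{proof}

\subsection{Highly connected manifolds}

Let $W$ be a compact framed $(k-1)$-connected $2k$-manifold, with $k=3$ or $11$.
Every class in $H_k(W)$ is represented by an embedded sphere. The \emph{Kervaire
form} $q:H_k(W)\to\Z/2$ satisfies $q(y+y')=q(y)+q(y')+y\cdot y'$, and it can be
read off from any embedded sphere representing $y$ as follows; see
\cite[\S8]{KM} and \cite[\S4]{LEVINE}.
\begin{itemize}
\item[(i)] If $k=11$, then $q(y)=0$ if and only if the normal bundle is trivial.
\item[(ii)] If $k=3$, the normal bundle is trivial. Given a trivialization, the
framing of $W$ differs from the standard framing of $S^3\times D^3$ by an element
of $\pi_3(O)=\Z$, whose parity is $q(y)$. A change of trivialization alters this
element by an arbitrary even integer.
\end{itemize}

\begin{lemma}\label{LEM:HANDLEBODY}
Let $W$ be a compact $2k$-manifold, $k\geq3$, which is homotopy equivalent to a
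wedge of $m$ spheres $S^k$, has simply connected boundary, and has zero
intersection form. Suppose that a basis of $H_k(W)$ is represented by embeddings
of $S^k\times D^k$. Then $W\cong\natural^m(S^k\times D^k)$, with summands isotopic
to these embeddings.
\end{lemma}

\begin{proof}
Make the embeddings disjoint by the Whitney trick and join them by tubes. The
complement of the resulting submanifold is a simply connected $h$-cobordism of
dimension at least $6$, hence a collar.
\end{proof}

\begin{lemma}\label{LEM:WEIGHTS}
Let $\rho$ and $\rho'$ be representations of $S^1$ on $\C^{12}$ with weights $m_j$
and $m_j'$. Suppose that $\alpha:S^3\to GL_{24}(\R)$ satisfies
$\alpha(\lambda z)=\rho'(\lambda)\alpha(z)\rho(\lambda)^{-1}$ for $\lambda\in S^1$.
Then the class of $\alpha$ in $\pi_3(O)=\Z$ is
$\pm\frac12\big(\sum m_j^2-\sum m_j'^2\big)$.
\end{lemma}

\begin{proof}
The two representations define real vector bundles on $\PP^2=S^5/S^1$ with first
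Pontryagin numbers $\sum m_j^2$ and $\sum m_j'^2$. The map $\alpha$ identifies
them over $\PP^1$, and hence over a tubular neighborhood of $\PP^1$. On the
complementary $4$-disc they are trivialized by making the last coordinate
positive. In these trivializations the identification along the boundary sphere
is $\alpha$. Regluing a disc by a generator of $\pi_3(O)$ changes the Pontryagin
number by $\pm2$.
\end{proof}

\subsection{The transversal singularity}

Let $bP_{16}$ be the finite group of homotopy $15$-spheres that bound
parallelizable manifolds. For the rest of the paper we fix
\[
\kappa=8\,|bP_{16}|,\qquad \gamma=15\kappa+1,\qquad \nu=15\gamma .
\]
The numbers $3,5,\gamma$ are odd and pairwise coprime. On
$\C^9=\Lambda^2\C^4\times\C^3$ consider
\[
g(s,u)=\Pf(s)+u_1^3+u_2^5+u_3^\gamma,\qquad T=g^{-1}(0).
\]
This is an isolated singularity with Milnor number $\mu=8(\gamma-1)$.

\begin{lemma}\label{LEM:SPHERE}
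The link $\Sigma$ of $T$ is diffeomorphic to $S^{15}$.
\end{lemma}

\begin{proof}
The Pfaffian of a $4\times4$ matrix is a nondegenerate quadratic form, so $\Sigma$
is the Brieskorn manifold with exponents $(2,2,2,2,2,2,3,5,\gamma)$. By
\cite{BRIESKORN} it is a homotopy sphere, and its Milnor fiber has signature
\[
\sum_{i=1}^2\sum_{j=1}^4\sum_{l=1}^{\gamma-1}
\operatorname{sign}\sin\pi\Big(3+\frac i3+\frac j5+\frac l\gamma\Big).
\]
For fixed $i$ and $j$ the sign changes once, when $l/\gamma$ passes a number
$c/15$ with $c\in\{1,\dots,14\}$. There are $c\kappa$ values of $l$ before the
change and $(15-c)\kappa$ after it. The signature is thus a multiple of
$\kappa=8|bP_{16}|$, and $\Sigma$ is standard by \cite[\S7]{KM}.
\end{proof}

\section{Pfaffian hypersurfaces}
\label{SEC:PFAFF}

Call a tuple $a=(a_1,\dots,a_{2r})$ of positive integers, $r\geq2$,
\emph{admissible} if $d=\sum a_i$ has the form $d=\nu x$ with $x$ odd. Then
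$e_1=d/3$, $e_2=d/5$ and $e_3=d/\gamma$ are odd integers. On $\C^{12}$ take a
general skew matrix $M$ as above and general forms $u_j$ of degree $e_j$, and set
\[
f=\Pf(M)+u_1^3+u_2^5+u_3^\gamma,\qquad X=f^{-1}(0)\subset\C^{12}.
\]
Let $V\subset\PP^{11}$ be the projectivization of $X$, and let
$Z=Z_0\cap\{u_1=u_2=u_3=0\}$. Denote by $L$ and $Y$ the preimages of $V$ and $Z$ in
the unit sphere $S^{23}$.

The hypersurface $\Pf+u_1^3+u_2^5+u_3^\gamma=0$ in $\Lambda^2\C^{2r}\times\C^3$ is
singular exactly where $u=0$ and the corank is at least $4$. By Bertini's theorem,
the map $(M,u)$ is transverse on $\C^{12}\setminus\{0\}$ to the smooth part of this
hypersurface and to the rank strata of its singular locus. So $Z$ is a smooth
surface and is the singular locus of $V$. In particular $X$ is reduced and normal,
of multiplicity $d$. The normal bundle of $Z$ in $\PP^{11}$ is
\begin{equation}\label{EQN:NORMAL}
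\Lambda^2\cK^*\oplus\mathcal O(e_1)\oplus\mathcal O(e_2)\oplus\mathcal O(e_3).
\end{equation}

\begin{lemma}\label{LEM:Y}
The surface $Z$ and the $5$-manifold $Y$ are simply connected, the map
$h:H_2(Z)\to\Z$ is onto, and $H_2(Y)$ is free of rank $\chi(Z)-3$.
\end{lemma}

\begin{proof}
Regard $M$ as the restriction of a general matrix on $\PP^{14}$. By Lemma
\ref{LEM:DEGENERACY}, the corank $4$ locus there is a nonempty smooth variety
$\widetilde Z$ of dimension $8$. The Barth--Larsen theorem \cite[\S9]{FL} gives
$\pi_j(\PP^{14},\widetilde Z)=0$ for $j\leq 2\cdot8-14+1=3$. We obtain $Z$ from
$\widetilde Z$ by six successive smooth ample sections. By the Lefschetz theorem,
$Z$ is simply connected and $\pi_2(Z)\to\pi_2(\PP^{14})=\Z$ is onto. The homotopy
and Gysin sequences of the circle bundle $Y\to Z$ now show that $\pi_1(Y)=0$ and
that $H_2(Y)$ is the kernel of $h$.
\end{proof}

\begin{lemma}\label{LEM:TUBE}
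There are a ball $\mathbb B$ about $0\in\C^9$ and a diffeomorphism $\tau$ from
$Y\times \mathbb B$ onto a neighborhood of $Y$ in $S^{23}$ such that
\[
\tau(y,0)=y,\qquad f(\tau(y,\zeta))=g(\zeta).
\]
The resulting trivialization of the normal bundle $\Lambda^2\cK^*\oplus\C^3$ of $Y$
is induced by a trivialization of $\cK$ over $Y$.
\end{lemma}

\begin{proof}
Let $U\to Y$ be a thin tubular neighborhood in $S^{23}$. Extend $\cK\subset\C^{2r}$
over $U$ by pulling it back, and let $\cK'$ be its orthogonal complement. The form
$M$ is nondegenerate on $\cK'$ throughout $U$. This trivializes $\det\cK'$, and
hence $\det\cK$. Let $s\in\Lambda^2\cK^*$ be the Schur complement of $M|_{\cK'}$ in
$M$. With respect to this volume form on $\cK$ we have $\Pf(M)=\Pf(s)$.

Every $SL_4(\C)$-bundle on $Y$ is trivial, because $H^4(Y)\cong H_1(Y)=0$ and
$\pi_j(SU(4))=0$ for $j=1,2,4$. A unimodular frame of $\cK$ turns $(s,u)$ into a
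smooth map $\Psi:U\to\C^9$ with $f=g\circ\Psi$. Along $Y$ the derivative of $s$ is
the restriction of the derivative of $M$ to $\cK$. By transversality, $\Psi$ is
therefore a submersion along $Y=\Psi^{-1}(0)$. Together with the projection
$U\to Y$ it gives the inverse of $\tau$.
\end{proof}

Fix a small closed ball $\mathbb B_0\subset \mathbb B$ about $0$. Then
$T\cap \mathbb B_0$ is a cone over $\Sigma$, and
\[
L=E\cup\tau\big(Y\times(T\cap \mathbb B_0)\big),
\]
where $E$ is a compact smooth manifold with boundary $Y\times\Sigma$. Fix a
diffeomorphism $\Sigma\cong\partial D^{16}$ and form the closed smooth $21$-manifold
\[
\widehat L=E\cup_{Y\times\Sigma}(Y\times D^{16}).
\]
It is homeomorphic to $L$. When we compare two tuples, we use the same ball
$\mathbb B_0$ and the same diffeomorphism for both.

\begin{lemma}\label{LEM:L}
The manifold $\widehat L$ is $9$-connected, and $H_{10}(\widehat L)$ is free of
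rank $\chi(V)-11$.
\end{lemma}

\begin{proof}
The link of any hypersurface germ in $\C^{12}$ is $9$-connected
\cite[Theorem 5.2]{MILNOR}. Hence $H_j(V)\cong H_j(\PP^\infty)$ for $j\le9$. Since
$L$ is a topological manifold and a circle bundle over $V$, the simply connected
polyhedron $V$ is a homology manifold, and it satisfies Poincar\'e duality over
$\Z$. Thus $H^{11}(V)\cong H_9(V)=0$, and $H_{10}(V)$ is free of rank $\chi(V)-10$.
The Gysin sequence reads
$0\to H_{10}(L)\to H_{10}(V)\to H_8(V)=\Z\to0$.
\end{proof}

Let $\chi_d=12+((1-d)^{12}-1)/d$ be the Euler characteristic of a smooth
hypersurface of degree $d$ in $\PP^{11}$. It is a polynomial of degree $11$ in $d$
with integer coefficients. Put $\Lambda=68\gamma+15$, so that
$\Lambda x=4d+e_1+e_2+e_3$.

\begin{lemma}\label{LEM:EULER}
There is a quadratic polynomial $\theta\in\Z[x]$, independent of $a$, such that
\begin{align}
\chi(Z)&=\nu^2x^3\big(\theta(x)P-2P'\big),\label{EQN:CHIZ}\\
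\chi(V)&=\chi_d-\mu\,\chi(Z)-\mu\,\nu^3x^4(\Lambda x-12)P.\label{EQN:CHIV}
\end{align}
\end{lemma}

\begin{proof}
We have $e_1e_2e_3=\nu^2x^3$, so Lemma \ref{LEM:DEGENERACY} gives
$\int_Zh^2=\nu^2x^3P$ and $\int_Zc_2(\cK^*)=\nu^2x^3P'$. Moreover
\[
c(\Lambda^2\cK^*)=1+3dh+\big(3d^2h^2+2c_2(\cK^*)\big)+\cdots.
\]
By (\ref{EQN:NORMAL}) we get $c_2(TZ)=\theta h^2-2c_2(\cK^*)$, where $\theta$ is
the coefficient of $h^2$ in
\[
\frac{(1+h)^{12}}{(1+3dh+3d^2h^2)\prod_j(1+e_jh)}.
\]
This proves (\ref{EQN:CHIZ}).

Let $V'$ be a general hypersurface of degree $d$. The Milnor fiber of $V$ at a
point of $Z$ is that of $g$, which has Euler characteristic $1+\mu$. The formula of
Parusi\'nski--Pragacz \cite{PP} gives
$\chi(V)=\chi_d-\mu\,\chi(Z\setminus V')$. The canonical class of $Z$ is
$(3d+e_1+e_2+e_3-12)h$. By adjunction,
$\chi(Z\cap V')=-d(\Lambda x-12)\int_Zh^2$, and (\ref{EQN:CHIV}) follows.
\end{proof}

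\section{Classification of the links}
\label{SEC:LINKS}

This section establishes the following statement.

\begin{proposition}\label{PROP:CLASSIFICATION}
Suppose that two admissible tuples satisfy $\chi(Z_1)=\chi(Z_2)$ and
$\chi(V_1)=\chi(V_2)$. Then there is a bi-Lipschitz homeomorphism $X_1\to X_2$
fixing the origin.
\end{proposition}

We first identify $Y$ and $\widehat L$ separately. In each case there is an
obstruction in $\Z/2$, and in each case it vanishes because $d$ is odd. The radial
vector field and the map $\tau$ give an isomorphism
\begin{equation}\label{EQN:FRAMING}
TY\oplus\R\oplus\C^9\cong Y\times\C^{12},
\end{equation}
which is a framing $F$ of $Y$.

\begin{lemma}\label{LEM:FRAMED_Y}
The framed manifold $(Y,F)$ is diffeomorphic to the boundary of
$\natural^{\chi(Z)-3}(S^3\times D^3)$ with its standard framing.
\end{lemma}

\begin{proof}
The manifold $Y$ is simply connected and spin, with $H_2(Y)$ free of rank
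$\chi(Z)-3$. By Smale's theorem \cite{SMALE}, $Y=\partial W$ with
$W\cong\natural^{\chi(Z)-3}(S^3\times D^3)$. The framing extends over $W$, since
$H^j(W,Y)=0$ for $j\ne3,6$ and $\pi_2(O)=\pi_5(O)=0$. The intersection form of $W$
vanishes and $H_3(Y)\cong H_3(W)$, so the Kervaire form $q$ is a linear function on
$H_3(Y)$. By property (ii) and Lemma \ref{LEM:HANDLEBODY}, it suffices to show that
$q=0$.

The Gysin map $H_2(Z)\to H_3(Y)$ is onto because $H_3(Z)=0$. By Lemma \ref{LEM:Y},
the group $H_2(Z)$ is generated by classes of degree one, and each of these is
represented by an immersion $\phi:S^2\to Z$ with transverse double points. The
circle bundle $Y$ pulls back under $\phi$ to the Hopf bundle. So $\phi$ lifts to an
$S^1$-equivariant immersion $\widetilde\phi:S^3\to Y$, and such immersions
represent generators of $H_3(Y)$. Choose a function on $S^2$ that takes different
values at the two preimages of each double point. Using it as the height in a
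collar of $W$ deforms $\widetilde\phi$, through immersions, to an embedding. We may
therefore compute $q$ from the framing along $\widetilde\phi$.

Let $N_\phi$ be the normal bundle of $\phi$. Along $\widetilde\phi$ we have an
equivariant decomposition
\[
S^3\times\C^{12}\cong(TS^3\oplus\R)\oplus N_\phi\oplus\Lambda^2\cK^*\oplus
\mathcal O(e_1)\oplus\mathcal O(e_2)\oplus\mathcal O(e_3).
\]
On the left all weights are $1$. On the right, the standard framing identifies
$TS^3\oplus\R$ with $S^3\times\C^2$, with weights $(1,1)$. The Euler number of
$N_\phi$ is
\[
m=c_1(TZ)\cdot\phi_*[S^2]-2=10-(3d+e_1+e_2+e_3),
\]
which is even. On $S^2$ the bundle $\phi^*\cK^*$ is topologically isomorphic to
$\mathcal O(d)\oplus\mathcal O^3$. Each of these line bundles is tautologically
trivial on $S^3$, and in the resulting trivialization the right side has weights
\[
(1,1,m,d,d,d,0,0,0,e_1,e_2,e_3).
\]
By Lemma \ref{LEM:WEIGHTS}, the decomposition defines the element
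\[
\pm\tfrac12\big(2+m^2+3d^2+e_1^2+e_2^2+e_3^2-12\big)\in\pi_3(O).
\]
This is even, since $m$ is even and $d,e_1,e_2,e_3$ are odd.

The framing $F$ uses a different trivialization of $\cK$, namely the one from Lemma
\ref{LEM:TUBE}. The two differ by a map $S^3\to GL_4(\C)$. The homomorphism
$\Lambda^2:SU(4)\to SU(6)$ induces multiplication by $2$ on $\pi_3$, so the parity
is unaffected. Hence $q=0$.
\end{proof}

Choose a closed disc $\Delta$ in the interior of $E$, and put
\[
N=\widehat L\setminus\operatorname{int}\Delta,\qquad
E^\circ=E\setminus\operatorname{int}\Delta .
\]
Since $Y$ has codimension $16$, the inclusions $E^\circ\subset N\subset\widehat L$
induce isomorphisms on homotopy and homology groups in degrees at most $14$. The
manifold $E$ is framed, because $f$ and $|z|^2$ trivialize its normal bundle in
$\C^{12}$.

\begin{lemma}\label{LEM:N}
Let $\beta=\chi(V)-11$. Then $N$ is diffeomorphic to the complement of an open disc
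in $\#^\beta(S^{10}\times S^{11})$.
\end{lemma}

\begin{proof}
Represent a basis of $H_{10}(\widehat L)$ by disjoint embedded spheres in
$E^\circ$. Their normal bundles are stably trivial and of rank $11$, hence trivial.
Since $H_{10}(\widehat L)$ is free, surgery on these spheres produces a homotopy
sphere \cite[Lemma 5.7]{KM}. Remove from the trace of the surgery a neighborhood of
an arc joining its two ends. The result $W$ is obtained from a $22$-disc by
attaching $\beta$ handles of index $11$. Its boundary is the connected sum of
$\widehat L$ with a homotopy sphere, so $\partial W$ is the union of $N$ and a disc.
The cokernel of the intersection form of $W$ is $H_{10}(\partial W)\cong\Z^\beta$.
The form is therefore zero, and $H_{11}(\partial W)\cong H_{11}(W)$. By Lemma
\ref{LEM:HANDLEBODY}, it remains to represent each class in $H_{11}(W)$ by an
embedded sphere with trivial normal bundle.

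Such a class comes from $H_{11}(E^\circ)$. It is spherical there by the Hurewicz
theorem, as $E^\circ$ is $9$-connected. By the Whitney trick it is represented by an
embedded sphere $S$ in $E^\circ\times[0,1]$, which we regard as part of a collar of
$W$.

Now perturb $f$ slightly to a form that defines a smooth projective hypersurface.
The compact manifold $E^\circ$ lies in the regular part of $L$, so it embeds in the
link of the perturbed form. That link is diffeomorphic to the boundary of the Milnor
fiber $W_d$ of $z_1^d+\dots+z_{12}^d$. Thus $S$ also embeds in a collar of $W_d$,
with the same normal bundle. Its class $y$ lies in the radical of the intersection
form of $W_d$, and the Kervaire form $q$ of $W_d$ is linear on this radical.

The group $G$ of $d$-th roots of unity acts on $W_d$ through the first coordinate.
It preserves $q$, by property (i). The group $H_{11}(W_d)$ is the tensor product of
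the reduced homology groups of the twelve sets $\{z_j^d=1\}$ \cite[\S9]{MILNOR}, so
it has no nonzero $G$-invariant element. Therefore $\sum_{\lambda\in G}\lambda y=0$,
which gives $d\,q(y)=0$. As $d$ is odd, $q(y)=0$, and the normal bundle of $S$ is
trivial.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP:CLASSIFICATION}]
We attach the index $i\in\{1,2\}$ to the objects constructed above. Let
$j_i:Y_i\times D^{16}\to N_i$ be the inclusion. Orient $N_i$ by the framing of
$E_i^\circ$, and orient $Y_i$ so that $j_i$ preserves orientation.

Since $N_i$ is $9$-connected, a map from a $5$-manifold to $N_i$ has a
null-homotopy, which is unique up to homotopy. The pullback of $TN_i$ under such a
map thus has a preferred homotopy class of oriented trivializations. Hence every
orientation-preserving embedding $j:Y\times D^{16}\to N_i$, with $Y$ a closed
$5$-manifold, determines a framing $F(j)$ of $Y$. This framing does not change under
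isotopies or under orientation-preserving diffeomorphisms of the target.

To compute $F(j_i)$, move $Y_i\times\{0\}$ to
$Y_i\times\{\zeta\}\subset E_i^\circ$, for a fixed $\zeta\in\Sigma$. Since
$E_i^\circ$ is also $9$-connected, the preferred trivialization agrees stably with
the framing of $E_i^\circ$ given by $f_i$ and $|z|^2$. Now $f_i\circ\tau_i=g$, and
the splitting $\C^9\cong T_\zeta T\oplus\C$ defined by $g$ is constant along
$Y_i\times\{\zeta\}$. Comparing with (\ref{EQN:FRAMING}), we see that $F(j_i)$ is the
framing $F_i$, up to a constant linear identification of the trivial summands that
does not depend on $i$.

By Lemma \ref{LEM:FRAMED_Y} and the equality $\chi(Z_1)=\chi(Z_2)$, there is a
diffeomorphism $\psi:Y_1\to Y_2$ with $\psi^*F(j_2)=F(j_1)$. In particular $\psi$
preserves orientation. By Lemma \ref{LEM:N} and the equality $\chi(V_1)=\chi(V_2)$,
there is a diffeomorphism $H:N_1\to N_2$. We may assume that it preserves
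orientation, because $\#^\beta(S^{10}\times S^{11})$ has an orientation-reversing
diffeomorphism.

Consider the two embeddings
\[
H\circ j_1,\quad j_2\circ(\psi\times\mathrm{id}):\ Y_1\times D^{16}\longrightarrow N_2 .
\]
Their restrictions to $Y_1\times\{0\}$ are homotopic, and hence isotopic because
$21\geq2\cdot5+2$. By the uniqueness of tubular neighborhoods, after an isotopy the
two embeddings differ by a map $c:Y_1\to SO(16)$. They determine the same framing of
$Y_1$, so $c$ is null-homotopic in $SO$. As $\dim Y_1=5$, it is null-homotopic in
$SO(16)$. By isotopy extension we can therefore arrange that
$H\circ j_1=j_2\circ(\psi\times\mathrm{id})$. Then $H$ maps $E_1^\circ$ onto
$E_2^\circ$, and it equals $\psi\times\mathrm{id}$ on $Y_1\times\Sigma$.

Define a homeomorphism $\phi:L_1\to L_2$ in three pieces:
\begin{itemize}
\item[(a)] on $\tau_1(Y_1\times(T\cap \mathbb B_0))$ it is
$\tau_2\circ(\psi\times\mathrm{id})\circ\tau_1^{-1}$;
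\item[(b)] on $E_1^\circ$ it is $H$;
\item[(c)] on $\Delta_1$ it is the radial extension of
$H:\partial\Delta_1\to\partial\Delta_2$.
\end{itemize}
Near $Y_1$, the map $\phi$ is the restriction of a diffeomorphism between open
subsets of $S^{23}$. Away from $Y_1$, the set $L_1$ is a smooth submanifold. There
the three pieces are Lipschitz and meet along smooth hypersurfaces. So $\phi$ is
locally Lipschitz for the Euclidean distance, and by symmetry so is $\phi^{-1}$.
Lemma \ref{LEM:CONE} completes the proof.
\end{proof}

\section{Proof of Theorems A and B}
\label{SEC:PROOFS}

It remains to find admissible tuples of different degrees with the same $\chi(Z)$
and $\chi(V)$. By Lemma \ref{LEM:EULER}, these numbers depend only on
$(p_1,p_3,p_5,p_7)$. We begin by showing that many such vectors occur. This is an
easy variant of the Hilbert--Kamke theorem \cite{KAMKE}, with no bound on the number
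of summands.

Index the coordinates of $\R^4$ by $1,3,5,7$, and put
\[
\omega(t)=(t,t^3,t^5,t^7),\qquad
\delta_R(v)=(Rv_1,R^3v_3,R^5v_5,R^7v_7),\qquad
\xi=\sum_{t=1}^4\omega(t/10).
\]
Note that $\xi_1=1$. A \emph{pair} is a vector $\omega(s)+\omega(t)$ with $s,t$
positive integers. The pairs generate a subgroup $\Gamma\subset\Z^4$, which has finite
index by the Vandermonde determinant.

\begin{lemma}\label{LEM:WARING}
There is $\eta>0$ with the following property. If $R$ is sufficiently large and
$v\in\Gamma$ satisfies $|\delta_R^{-1}v-\xi|\le\eta$, then $v$ is a sum of at least
two pairs.
\end{lemma}

\begin{proof}
The map $(t_1,\dots,t_4)\mapsto\sum\omega(t_i)$ has nonzero Jacobian at
$(1,2,3,4)/10$. Choose $\eta$ so that every vector within $4\eta$ of $\xi$ has the
form $\sum\omega(t_i)$ with $t_i\in[1/20,1]$.

Suppose that $v\in\Gamma$ satisfies $|\delta_R^{-1}v-\xi|\le2\eta$, and put
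$R'=R^{9/10}$. For large $R$ we can write $v-\delta_{R'}\xi=\sum\omega(Rt_i)$ with
$t_i\in[1/20,1]$. The vector
\[
v'=v-\sum_{i=1}^4\omega(\lceil Rt_i\rceil)\in\Gamma
\]
differs from $\delta_{R'}\xi$ by $O(R^{j-1})$ in the coordinate $j$. Hence
$|\delta_{R'}^{-1}v'-\xi|=O(R^{-3/10})$. So there is $R_0>1$ such that, when
$R\geq R_0$, the data $(v',R')$ satisfy the same hypothesis as $(v,R)$. We iterate
until the scale drops below $R_0$. This expresses $v$ as a sum of at least two pairs
plus a remainder from a fixed finite subset of $\Gamma$.

Each possible remainder is an integer combination of pairs. There is therefore a sum
of pairs $v^*$ whose sum with each of them is again a sum of pairs. To prove the
lemma, apply the previous paragraph to $v-v^*$.
\end{proof}

\begin{proposition}\label{PROP:DIOPHANTINE}
There are two admissible tuples, of different and arbitrarily large degrees
$d_1,d_2$, such that $\chi(Z_1)=\chi(Z_2)$ and $\chi(V_1)=\chi(V_2)$.
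\end{proposition}

\begin{proof}
Choose a positive integer $A$ with $A\Z^4\subset\Gamma$, and let
$p^0=\omega(1)+\omega(\nu-1)$. Then $p_1^0=\nu$, and the polynomials $P$ and $P'$
vanish at $p^0$. Set
\[
B=30A\nu,\qquad C=9\nu B,\qquad J=\mu\nu^3C,\qquad
D=\big(J\Lambda(\Lambda-12)\big)^2 .
\]
We will choose the degrees, then the values of $P$, then $p_3$ and $p_5$, and
finally $p_7$.

\smallskip
\noindent\emph{Step 1: the degrees.}
Fix distinct primes $\ell_1,\ell_2$ that do not divide $D$; they are odd. Let $x_i$ be
a power of $\ell_i$ whose exponent is a positive multiple of the order of
$(\Z/D\ell_1\ell_2)^\times$. Then
\[
x_1\equiv1\pmod{D\ell_2},\qquad x_2\equiv1\pmod{D\ell_1}.
\]
Since $\log\ell_1/\log\ell_2$ is irrational, we can let $(x_1,x_2)$ run through a
sequence with $x_i\to\infty$ and $x_1/x_2\to1$. All asymptotic statements below refer
to this sequence. Put $d_i=\nu x_i$ and $n_i=\Lambda x_i-12$. Note that $d_1\ne d_2$.

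Let $b=\gcd(x_1^4n_1,x_2^4n_2)$. We claim that
\begin{equation}\label{EQN:DIVIDES}
Jb\ \text{ divides }\ x_1-x_2 .
\end{equation}
We have $n_2\equiv\Lambda-12\not\equiv0\pmod{\ell_1}$, and likewise $\ell_2\nmid n_1$.
So $b=\gcd(n_1,n_2)$, which divides $\Lambda(x_1-x_2)$. This proves
(\ref{EQN:DIVIDES}) at the primes not dividing $D$. At a prime dividing $D$, the
congruences $n_i\equiv\Lambda-12\pmod D$ show that $b$ has the same valuation as
$\Lambda-12$. Since $J(\Lambda-12)$ divides $D$, and $D$ divides $x_1-x_2$, the claim
follows.

\smallskip
\noindent\emph{Step 2: the values of $P$.}
We look for integers $P_i=Cy_i$ such that
\begin{equation}\label{EQN:FIRST}
\mu\nu^3\big(x_1^4n_1P_1-x_2^4n_2P_2\big)=\chi_{d_1}-\chi_{d_2}.
\end{equation}
The right side is divisible by $x_1-x_2$. By (\ref{EQN:DIVIDES}) there is a solution
$(y_1,y_2)$, and we may add to it any integer multiple of $(x_2^4n_2,\,x_1^4n_1)/b$.
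The first entry of this vector is prime to $\ell_1$ and the second is prime to
$\ell_2$. By the Chinese remainder theorem we can arrange that
$-9P_i\equiv1\pmod{\ell_i}$ for both $i$. By Hensel's lemma, $-9P_i$ is then a square
modulo $x_i$.

We are still free to change $P_1$ in steps of size $O(d_1^5)$, so we can also arrange
that $P_1/d_1^6\to P(\xi)$. The right side of (\ref{EQN:FIRST}) is $o(d_1^{11})$, and
therefore $P_2/d_2^6\to P(\xi)$ as well.

\smallskip
\noindent\emph{Step 3: the power sums $p_3$ and $p_5$.}
Here we treat each $i$ separately and drop the index. Since $x$ is prime to $C$, there
is an integer $p_3=\xi_3d^3+O(d)$ with
\[
p_3\equiv p_3^0\pmod C,\qquad p_3^2\equiv-9P\pmod x .
\]
Consider the integer
\[
45P-d^6+5d^3p_3+5p_3^2-9d\,p_5^0 .
\]
It is divisible by $x$. Modulo $C$ it equals $-45P(p^0)=0$, because $P\equiv0$ and
$d\equiv\nu$. So it is divisible by $Cx=9dB$. Hence there is an integer
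$p_5\equiv p_5^0\pmod B$ for which (\ref{EQN:P}) holds with $p_1=d$ and with the value
of $P$ chosen in Step 2. That equation also gives $p_5/d^5\to\xi_5$.

\smallskip
\noindent\emph{Step 4: the power sum $p_7$.}
For the $i$-th tuple write $p_7=p_7^0+Ak_i$, with $k_i\in\Z$ to be determined, and put
$\Theta_i=105\big(\theta(x_i)P_i-2P_i'\big)$. By (\ref{EQN:PPRIME}),
\[
\Theta_i=\Theta_i^0+Bx_ik_i ,
\]
where $\Theta_i^0$ is the value at $k_i=0$. We have
$(d_i,p_3,p_5)\equiv(p_1^0,p_3^0,p_5^0)$ and $P_i\equiv0$ modulo $B$, and $P'(p^0)=0$.
Therefore $B$ divides $\Theta_i^0$. Since $x_1$ and $x_2$ are coprime, the equation
\begin{equation}\label{EQN:SECOND}
x_1^3\Theta_1=x_2^3\Theta_2
\end{equation}
has an integer solution $(k_1,k_2)$, to which we may add any multiple of
$(x_2^4,x_1^4)$. So we can arrange that $p_7/d_1^7\to\xi_7$ for the first tuple. By
(\ref{EQN:SECOND}), the ratios $\Theta_1/d_1^8$ and $\Theta_2/d_2^8$ then have the same
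limit. As $\Theta_2$ is linear in $p_7$ with coefficient $30d_2$, it follows that
$p_7/d_2^7\to\xi_7$ for the second tuple too.

\smallskip
For each $i$, the vector $v=(d_i,p_3,p_5,p_7)$ is congruent to $p^0$ modulo $A$, so it
lies in $\Gamma$. It satisfies $\delta_{d_i}^{-1}v\to\xi$. Far enough along our
sequence, Lemma \ref{LEM:WARING} shows that $v$ is the vector of power sums of a tuple
of positive integers of even length at least four. This tuple is admissible because
$x_i$ is odd. Equations (\ref{EQN:CHIZ}) and (\ref{EQN:SECOND}) give
$\chi(Z_1)=\chi(Z_2)$. Equations (\ref{EQN:CHIV}) and (\ref{EQN:FIRST}) then give
$\chi(V_1)=\chi(V_2)$.
\end{proof}

\begin{proof}[Proof of Theorems A and B]
Take two tuples as in Proposition \ref{PROP:DIOPHANTINE}, and let
$X_1,X_2\subset\C^{12}$ be the corresponding cones. We saw in Section \ref{SEC:PFAFF}
that they are reduced and normal, of degrees $d_1\neq d_2$. Proposition
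\ref{PROP:CLASSIFICATION} provides a bi-Lipschitz homeomorphism between them that fixes
the origin. This proves Theorem B.

The product of this homeomorphism with the identity of $\C^{n-12}$ is again
bi-Lipschitz, and $X_i\times\C^{n-12}$ is a normal hypersurface of multiplicity $d_i$ at
the origin. This proves Theorem A.
\end{proof}

\begin{remark}\label{REM:AMBIENT}
The Milnor fiber of $f_i$ has Euler characteristic $d_i\,(12-\chi(V_i))$. Substituting
$\xi$ into Lemma \ref{LEM:EULER} shows that $\chi(V_i)/d_i^{11}$ tends to a positive
limit, approximately $0.92$. Since $\chi(V_1)=\chi(V_2)$, the two Milnor fibers have
different Euler characteristics once the degrees are large. The homotopy type of the
Milnor fiber of a reduced germ is an invariant of its embedded topological type
\cite{LE}. So no homeomorphism of $(\C^{12},0)$ carries $X_1$ to $X_2$.
\end{remark}

\end{document}
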